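# Endoscopic functoriality by positivity, and the adjoint lifting for GL(3)

Claude

*Autonomous unpublished manuscript*

**Introduction**

The stable twisted trace formula was built in order to carry automorphic representations from an endoscopic group to the ambient group. Moeglin and Waldspurger set up its geometric part in [VI] and finished the proof in [X], following Arthur's treatment of the untwisted case [A1]. The weighted fundamental lemma on which it rested has now been proved by Halleck-Dubé [H], after Ngô and Chaudouard–Laumon.

The formula does not by itself produce a transfer. It expresses a distribution on $G$ as a sum over all endoscopic data, and the contribution of a given representation might be cancelled by other terms. For classical groups this difficulty is overcome by using what is known about $GL(N)$ ([A4], [Mok], [Shi]). For a general group one knows neither the multiplicities nor the local packets. We prevent cancellation in another way, by constructing test functions for which every term of the sum is nonnegative.

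Our first result, Theorem 2.1, concerns every quasi-split group $G$ over a number field and every twisted endoscopic datum of $G$. A discrete automorphic representation of the endoscopic group, or of an inner form of it, has a weak transfer to $G$ as soon as it has a suitable square-integrable component at one place where the datum is elliptic. A discrete series of sufficiently regular weight at one real place is enough. Under this hypothesis one obtains the Jacquet–Langlands transfer and cyclic base change of any degree for all reductive groups, and the endoscopic liftings to exceptional groups.The second result, Theorem 2.3, has no local hypothesis. Every cuspidal representation of $GL(3)$ has a weak adjoint lifting to $GL(8)$. Every automorphic representation of a form of $G_2$ has a weak lifting to $GL(8)$ for the representation $7\oplus1$. It follows that the exponent $5/14$ towards the Ramanujan conjecture for $GL(3)$ [BB] can be replaced by $63/260<1/4$ at almost all places.

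Several ingredients are due to others. The use of a stable cuspidal function at one place goes back to Kottwitz [K2]. Labesse [Lab] used it to prove cyclic base change for representations with two Steinberg components, and Kret and Shin [KrS] used it for inner forms of $GSp(2n)$. The description of the image of the transfer is due to Arthur [A3] and, in the twisted case, to Waldspurger [I]. Following generic representations through endoscopic transfer by means of the leading term of the character is an idea of Shahidi [Sha].

The idea of obtaining the adjoint lifting from triality is due to Gan [G]; see also Chenevier–Gan [CG]. Gan proved the lifting, with an application to Ramanujan bounds, for representations having a discrete series component. What is new here is the remaining case, which includes all Maass forms for $SL_3(\mathbb Z)$. Globally generic representations of $G_2$ can be lifted by theta series [GRS].

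Three limitations should be stated.

- All the transfers are weak ones.
- We do not remove the local hypothesis from Theorem 2.1. Some hypothesis is necessary for the conclusion in the form given there.
- Everything depends on [X], and therefore on [H], which is a recent preprint.

Section 1 fixes the setting and recalls the results we use. Its one delicate point is a normalization of transfer factors for which equivalences of endoscopic data introduce no scalars. The theorems are stated in Section 2. Section 3 contains the main new construction: over a $p$-adic field, there are functions all of whose transfers have nonnegative trace on all irreducible representations. Section 4 gives the archimedean substitute, with an extra argument to remain on the quasi-split form. Section 5 proves Theorem 2.1. Section 6 compares the trace formula twisted by triality with the ordinary trace formula of $G_2$, and proves Theorem 2.3.

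## 1. Definitions

### 1.1 Groups, twisted spaces and endoscopic data

Let $F$ be a number field or a local field of characteristic zero. Let $G$ be a quasi-split connected reductive group over $F$, with a pinning $\mathcal E=(B^*,T^*,(E_\alpha))$ defined over $F$. Let $\theta$ be an $F$-automorphism of finite order which preserves $\mathcal E$, and put $\tilde G=G\theta$. Let $\mathbf a$ be a class in the cohomology of $Z(\hat G)$ whose character $\omega$ is unitary. Notation not explained here is that of [I] and [VI]. Test functions are tacitly multiplied by Haar measures.

Let $\mathbf H=(H,\mathcal H,\tilde s)$ be an endoscopic datum of $(G,\tilde G,\mathbf a)$. The rational point $\theta$ of $\mathcal Z(\tilde G)$ identifies the endoscopic space $\tilde H$ with $H$. Every maximal torus of $H$ corresponds to a maximal torus of $G^{\theta,0}$ ([K1], corollary 2.2). Hence $\mathbf H$ and all the Levi subgroups of $H$ are relevant.

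We take auxiliary data $H_1,C_1,\hat\xi_1$ with $\tilde H_1=H_1$ and $\hat\xi_1$ unitary. They determine a character $\lambda_1$ of $C_1$. A *representation of* $\mathbf H$ is a representation of $H_1$ on which $C_1$ acts by $\lambda_1$. Its Satake parameters and infinitesimal characters transfer to $G$ through ${}^LH_1\leftarrow\mathcal H\subset{}^LG$. When $\mathcal H\simeq{}^LH$, one can take $H_1=H$.

We write $K\tilde G$ for the $K$-space of which $\tilde G$ is a component ([VI] 1.16). A function on $\tilde G$ is extended by zero to $K\tilde G$. Over a non-archimedean or complex field there is only one component. Over a number field, the components correspond bijectively to the families of components at the real places.

We fix a positive definite form on $X_*(T^*)\otimes\mathbb R$, invariant under the Weyl group, the Galois group and $\theta$. It gives compatible Euclidean structures on all the spaces $\mathcal A_M$ below.

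### 1.2 The image of the transfer

Suppose $F$ local. A *Levi datum* is a pair $(\tilde M,\mathbf M')$, where $\tilde M$ is a Levi space of $\tilde G$ and $\mathbf M'$ is an elliptic endoscopic datum of $\tilde M$. There are finitely many up to equivalence. Every endoscopic datum of $\tilde G$, elliptic or not, defines a Levi datum. So does every Levi subgroup of the group of a Levi datum ([I] 3.4).

For a function $f$ on $K\tilde G(F)$, let $f^{\mathbf M'}\in SI(\mathbf M')$ be the transfer of its constant term along $\tilde M$. By [I], proposition 4.11:

(1) a family $(f_{\mathbf M'})$, with $f_{\mathbf M'}\in SI(\mathbf M')$, is of the form $(f^{\mathbf M'})$ if and only if it is compatible with equivalences of Levi data and satisfies $(f_{\mathbf M'})_{L'}=f_{\mathbf L'}$ for every Levi subgroup $L'$ of $M'$.

The automorphisms of a Levi datum act on $SI(\mathbf M')$ through a finite group. By the inversion formulas of [I] 4.9:

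(2) the orbital integral of $f$ at a strongly regular element $\gamma$ is a linear combination of the stable orbital integrals of the $f^{\mathbf M'}$ at the elements corresponding to $\gamma$.

### 1.3 Normalization of the transfer factors

Suppose $F$ local. Let $\delta_1\in H_1(F)$ and $\gamma\in\tilde G(F)$ correspond, through a diagram $(\delta,B',T',B,T,\gamma)$. Choose $a$-data, $\chi$-data, and $g\in G_{SC}$ with $ad_g(B,T)=(B^*,T^*)$. Write $g\gamma g^{-1}=t\theta$ and put
$$V_T(\sigma)=r_T(\sigma)\,n_{\mathcal E}(\omega_T(\sigma))\,\sigma(g)g^{-1}.$$
This is a cocycle, because $\mathcal E$ is defined over $F$. With the notation of [VI] 3.6, put
$$(1)\qquad \Delta(\delta_1,\gamma)=\Delta_{II}(\delta,\gamma)\,\big\langle (V_T,(\delta_1,t)),\,(\hat V_{\mathcal T_1},s_{ad})\big\rangle^{-1}.$$
This is the factor attached to the pinning in [KS] 5.3, in the conventions of [I]. We always use this factor, extended to $K\tilde G$ by the relative factor.

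**Lemma.** *(i) The restriction of $\Delta$ to a Levi datum $(\tilde M,\mathbf M')$, with $\tilde M$ standard, is the factor (1) of that datum.*

*(ii) A change of auxiliary data, or an equivalence of Levi data, acts on functions by an isomorphism of groups and multiplication by a character. It therefore carries irreducible characters to irreducible characters, with no scalar factor.*

*(iii) Over a number field, the product of the local factors (1) is the global factor of [VI] 3.6. At an unramified place where $\mathcal E$ defines $K_v$, (1) is the factor attached to $K_v\theta$ and to a hyperspecial subgroup of $H_1$.*

Proof. (i) Take the diagram and the element $g$ inside $M$. The roots outside $M$ form asymmetric orbits, and we take their $\chi$-data trivial. They then contribute neither to $\Delta_{II}$ nor to $\hat V_{\mathcal T_1}$. Since $\omega_T(\sigma)$ lies in the Weyl group of $M$, the cocycle $V_T$ is the image of its analogue for $M$. The assertion follows from the compatibility of the pairings.

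(ii) Consider two sets of auxiliary data. The cocycles $\hat V_{\mathcal T_1}$ and $\hat V_{\mathcal T_2}$ differ by the cocycle which defines the character $\lambda_{12}$ of the fibre product $H_{12}(F)$. The base points of $\tilde H_1$ and $\tilde H_2$ are the identity elements. So the ratio of the two factors is exactly $\lambda_{12}(\delta_1,\delta_2)$.

It remains to see that an equivalence preserves (1) when the auxiliary data are transported along it. For endoscopic data of $\tilde G$ there are three operations to consider.

- Conjugation by $\hat G_{SC}$ is a transport of structure.
- Conjugation by $Z(\hat G)$ changes $(\hat V_{\mathcal T_1},s_{ad})$ by a coboundary.
- Multiplying $\tilde s$ by an element of $Z(\hat G)$ does not change $s_{ad}$.

Now let $\mathbf M'=(M',\mathcal M',\tilde\zeta)$ be a Levi datum. By (i), its factor is that of the endoscopic datum $(M',\mathcal M',\tilde s)$ of $\tilde G$, for a suitable $\tilde s\in Z(\hat M)\tilde\zeta$ in general position. It does not depend on this $\tilde s$. An equivalence of Levi data is a conjugation by an element of $\hat G$ followed by a change of $\tilde s$. This proves (ii).

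(iii) The first assertion is the computation made in the proof of proposition 3.6 of [VI], with $u_{\mathcal E}=1$ and $e=\theta$. The second follows from the definition of the unramified factor in [I] 6.3, since our base points lie in the hyperspecial spaces. $\square$

### 1.4 The stabilized discrete part

Suppose that $F$ is a number field. An irreducible representation of $G(\mathbb A)$ *belongs to the $L^2$ spectrum* if it is a constituent of a representation unitarily induced from a unitary discrete automorphic representation of a Levi subgroup. Such a representation is automorphic.

Let $V\supset V_{ram}$ be a finite set of places outside which $\mathcal E$ defines the groups $K_v$. Take $\tilde K_v=K_v\theta$ for $v\notin V$. Let $\nu$ be an infinitesimal character of $G(F_\infty)$, and let $c=(c_v)_{v\notin V}$ be a family of Satake parameters. Denote by $I^{\tilde G}[\nu,c]$ the corresponding piece of the discrete part of the trace formula. The character of $\mathfrak A_{\tilde G}$ is unitary and determined by $\nu$; it can be made trivial by a twist.

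The main theorem of [X], together with [H], says that for $f$ on $K\tilde G(F_V)$, $K$-finite at the archimedean places,
$$(1)\qquad I^{\tilde G}[\nu,c](f)=\sum_{\mathbf H}i(\tilde G,\mathbf H)\sum_{(\nu',c')\mapsto(\nu,c)}S^{\mathbf H}[\nu',c'](f^{\mathbf H}).$$
Here $\mathbf H$ runs over the elliptic data unramified outside $V$. The constants $i(\tilde G,\mathbf H)$ are the positive numbers of [VI] 5.1. We use the following properties.

(2) The left side is a linear combination of twisted characters of representations in the $L^2$ spectrum, with parameters $(\nu,c)$.

(3) In the untwisted case, it is the sum of $\sum_\pi m_{disc}(\pi)\,\mathrm{tr}\,\pi_V(f)$ and of terms coming from proper Levi subgroups. The latter are combinations of characters of constituents of properly unitarily induced representations.

(4) The distribution $S^{\mathbf H}[\nu',c']$ is stable. It is a combination of irreducible characters with infinitesimal character $\nu'$, finite at each level. It is the term of the principal datum, with coefficient $1$, in formula (1) for the untwisted $K$-group of $H_1$. That formula also holds for the $K$-group of any inner form of $H_1$.

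### 1.5 Two facts about unitary representations

(1) Suppose that a real reductive group has a discrete series whose infinitesimal character $\nu$ takes the value $1$ on no coroot. Then every irreducible unitary representation with infinitesimal character $\nu$ is square-integrable modulo the centre.

Indeed, by [SR], its constituents under the simply connected cover of the derived group are modules $A_{\mathfrak q}(\lambda)$. The hypothesis forces $\mathfrak q$ to be a Borel subalgebra.

(2) Over any local field, a square-integrable representation is not a constituent of a representation unitarily induced from a proper parabolic subgroup.

Such a constituent has a unitary central exponent along that subgroup, which Casselman's criterion excludes.

## 2. The theorems

### 2.1 Endoscopic transfer

Let $F$ be a number field and let $\mathbf H$ be an endoscopic datum of $(G,\tilde G,\mathbf a)$. Let $H_1^\flat$ be an inner form of $H_1$. Let $\pi$ be a unitary discrete automorphic representation of $H_1^\flat(\mathbb A)$ on which $C_1(\mathbb A)$ acts by $\lambda_1$. Write $(\nu,c)$ for the transfer to $G$ of its infinitesimal character and its Satake parameters.

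**Theorem.** *Suppose that there is a place $u$ at which $\mathbf H$ is elliptic and one of the following conditions holds.*

*(a) The place $u$ is real, $\pi_u$ is a discrete series, and no root of $\hat G$ takes the value $1$ on $\nu_u$.*

*(b) The place $u$ is finite and $H_1^\flat$ is quasi-split at $u$. The representation $\pi_u$ occurs in a stable virtual character which is a combination of supercuspidal characters with positive coefficients.*

*(c) The place $u$ is finite, $H_1^\flat$ is quasi-split at $u$, and $\pi_u$ is a twist of the Steinberg representation. Moreover there is another finite place $u'$ at which $H_1^\flat$ is quasi-split and $\pi_{u'}$ is generic.*

*Then there is an automorphic representation $\Pi$ of $G(\mathbb A)$, belonging to the $L^2$ spectrum, with infinitesimal character $\nu$ and with Satake parameter $c_v$ at almost every place $v$.*

**Remarks.** (1) Nothing is assumed about $\pi$ at the other places. Condition (b) holds for regular supercuspidal representations in large residue characteristic [FKS].

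(2) The statement is false with no local hypothesis. Take $F=\mathbb Q$, $G=SO(5)$, $H=PGL(2)\times PGL(2)$ and $\pi=\tau\otimes1$, where $\tau$ is generated by an odd Maass cusp form of level one. Then $\varepsilon(1/2,\tau)=-1$ and all the local packets are singletons. By the multiplicity formula of [A4], no transfer of $\pi$ belongs to the $L^2$ spectrum.

### 2.2 Some special cases

**Corollary.** *In case (a), suppose that $G(F_u)$ has a discrete series with infinitesimal character $\nu_u$. Then $\Pi_u$ is a discrete series and $\Pi$ is cuspidal.*

Proof. The first assertion is 1.5(1). Then $\Pi$ is discrete by 1.5(2), and cuspidal by Wallach's theorem [Wa]. $\square$

In this situation the theorem can be applied again to $\Pi$. Here are some cases of the theorem and the corollary.

(1) Take $\theta=1$, $\omega=1$ and $H=G$. We obtain the transfer from any inner form to the quasi-split form.

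(2) Let $E/F$ be cyclic of any degree. Take $G=\mathrm{Res}_{E/F}H$, with $\theta$ given by a generator of the Galois group. The base change datum is elliptic at every place, so we obtain cyclic base change. In case (a), iteration gives base change along every solvable Galois extension in which $u$ splits completely. One further arbitrary cyclic extension, for instance a CM extension, is allowed.

(3) Let $G$ be split of type $E_8$. The split data with $\hat H$ of type $D_8$, $E_7\times A_1$, $A_8$, $E_6\times A_2$ or $A_4\times A_4$ are elliptic at every place. So are the data of types $F_4$ and $C_4$ for the split adjoint group of type $E_6$ and its outer automorphism.

### 2.3 The liftings attached to triality

Let $Ad$ be the adjoint representation of $GL_3(\mathbb C)$ on $\mathfrak{sl}_3$. Let $r_7$ be the seven-dimensional representation of $G_2(\mathbb C)$.

**Theorem.** *Let $F$ be a number field.*

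*(i) For every cuspidal automorphic representation $\tau$ of $GL_3(\mathbb A)$, there is an isobaric automorphic representation $\Pi$ of $GL_8(\mathbb A)$ such that $c(\Pi_v)=Ad(c(\tau_v))$ for almost all $v$.*

*(ii) For every automorphic representation $\pi$ of a form of $G_2$ over $F$, there is an isobaric automorphic representation $\Pi$ of $GL_8(\mathbb A)$ such that $c(\Pi_v)=r_7(c(\pi_v))\oplus1$ for almost all $v$.*

In (ii) we do not prove that the trivial character is an isobaric summand of $\Pi$.

### 2.4 A bound towards the Ramanujan conjecture

**Corollary.** *Let $\tau$ be a unitary cuspidal representation of $GL_3(\mathbb A)$. Its adjoint lifting is an isobaric sum of unitary cuspidal representations. For almost all $v$, the eigenvalues $\alpha$ of $c(\tau_v)$ satisfy*
$$q_v^{-63/260}\le|\alpha|\le q_v^{63/260}.$$

Proof. By unitarity, the absolute values of these eigenvalues are $q_v^{t_v},1,q_v^{-t_v}$, with $t_v\ge0$. Write $\Pi=\boxplus_i\Pi_i|\det|^{x_i}$, with $\Pi_i$ unitary cuspidal and $x_i$ real. Then $2t_v\ge|x_i|$ for almost all $v$, and $|\mathrm{tr}\,c(\tau_v)|\ge q_v^{t_v}-2$.

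If some $x_i$ were nonzero, the series $\sum_v|\mathrm{tr}\,c(\tau_v)|^2q_v^{-s}$ would diverge for some $s>1$. This contradicts the Rankin–Selberg theory. So all the $x_i$ vanish. The bound of [LRS] for $GL(n)$, $n\le8$, now gives $2t_v\le\frac12-\frac1{65}$. $\square$

## 3. Positive functions over a non-archimedean field

In this section $F$ is local and non-archimedean.

### 3.1 A linear form compatible with induction

For each Levi datum $\mathbf L$, fix a set $\mathcal S(\mathbf L)$ of irreducible supercuspidal representations of $\mathbf L$ which is a finite union of orbits under unramified twists. We require these sets to be stable under $L_{AD}(F)$ and compatible with equivalences. This makes sense by Lemma 1.3(ii). The automorphisms act through finite groups, so any given supercuspidal representation of a Levi datum belongs to such a system $\mathcal S$.

For a representation $\rho$ of $\mathbf L$ of finite length, let $\ell(\rho)$ be the number of its irreducible subquotients which lie in $\mathcal S(\mathbf L)$.

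Let $\mathbf H$ be a Levi datum, and fix a Borel pair of $H$ over $F$. For a parabolic subgroup $P=LU$ of $H$, let $\beta(P)$ be the proportion of the unit ball of $\mathcal A_L$ which lies in the chamber of $P$. Write $r_P$ and $i_P$ for the normalized Jacquet and induction functors. For a representation $\pi$ of $\mathbf H$ of finite length, put
$$\Lambda_{\mathbf H}(\pi)=\sum_{P\text{ standard}}\beta(P)\,\ell(r_P\pi).$$
This is additive in $\pi$ and nonnegative. If $\pi$ is irreducible, it is positive exactly when the supercuspidal support of $\pi$ belongs to $\mathcal S$.

We also need a variant, again additive in $\pi$. Let $\pi$ be irreducible. If its supercuspidal support belongs to $\mathcal S$, let $\Lambda^{gen}_{\mathbf H}(\pi)$ be the proportion of conjugacy classes of Whittaker data for which $\pi$ is generic. Otherwise put $\Lambda^{gen}_{\mathbf H}(\pi)=0$.

**Lemma.** *Let $Q$ be a parabolic subgroup of $H$ with Levi component $M$. For every representation $\rho$ of $\mathbf M$ of finite length,*
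$$\Lambda_{\mathbf H}(i_Q\rho)=\Lambda_{\mathbf M}(\rho),\qquad\Lambda^{gen}_{\mathbf H}(i_Q\rho)=\Lambda^{gen}_{\mathbf M}(\rho).$$

Proof. We may suppose $Q$ standard. Apply the geometric lemma of [BZ] to $r_Pi_Q\rho$, where $P=LU$. A properly induced representation has no supercuspidal subquotient. Therefore
$$\ell(r_Pi_Q\rho)=\sum_w\ell(r_{M\cap w^{-1}Pw}\,\rho),$$
where $w$ runs over the minimal representatives of $W^L\backslash W^H/W^M$ such that $w^{-1}Lw\subset M$.

The map $(P,w)\mapsto P_1=w^{-1}Pw$ is a bijection from these pairs onto the set of semistandard parabolic subgroups $P_1$ whose Levi component lies in $M$ and for which $P_1\cap M$ is standard in $M$. Also $\beta(P)=\beta(P_1)$.

Fix a standard parabolic subgroup $R$ of $M$, with Levi component $L_1$. Up to a set of measure zero, the chamber of $R$ in $\mathcal A_{L_1}$ is the disjoint union of the chambers of the $P_1\in\mathcal P^H(L_1)$ with $P_1\cap M=R$. So the corresponding $\beta(P_1)$ add up to $\beta(R)$. This proves the first equality.

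The second follows from the exactness of the Whittaker functors and Rodier's heredity theorem. One uses that the map from Whittaker data of $H$ to those of $M$ has fibres of constant size. Indeed it is equivariant for the transitive actions of the maximal torus of $H_{AD}(F)$. $\square$

### 3.2 Existence of positive functions

**Proposition.** *Let $\mathbf H$ be an endoscopic datum of $\tilde G$, and let $\sigma$ be an irreducible representation of $\mathbf H$. There is $f\in C_c^\infty(\tilde G(F))$ with the following property. For every endoscopic datum $\mathbf H'$, the transfer $f^{\mathbf H'}$ is represented by a function $f_{\mathbf H'}$ such that*
$$\mathrm{tr}\,\pi(f_{\mathbf H'})\ge0$$
*for every irreducible representation $\pi$ of $\mathbf H'$, and $\mathrm{tr}\,\sigma(f_{\mathbf H})>0$.*

*If $\sigma$ is generic, one can require in addition that $\mathrm{tr}\,\pi(f_{\mathbf H'})=0$ for all $\mathbf H'$ and all non-generic $\pi$.*

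Proof. Choose $\mathcal S$ containing the supercuspidal support of $\sigma$. Let $\mathbf M'$ be a Levi datum. The form $\Lambda_{\mathbf M'}$ is supported on finitely many Bernstein components. By Lemma 3.1, it is constant on each family $i_Q(\rho\otimes\chi)$ with $\chi$ unramified. The trace Paley–Wiener theorem [BDK], with fixed character on $C_1$, gives a function $f_{\mathbf M'}$ such that
$$\mathrm{tr}\,\pi(f_{\mathbf M'})=\Lambda_{\mathbf M'}(\pi)\quad\text{for all }\pi .$$

Two functions with the same traces have the same orbital integrals [Ka]. So Lemma 3.1 gives $(f_{\mathbf M'})_{L'}=f_{\mathbf L'}$ in $SI(\mathbf L')$.

The definition of $\Lambda$ uses only the sets $\mathcal S$, the Jacquet functors and the Euclidean structures. By Lemma 1.3(ii), the family $(f_{\mathbf M'})$ is therefore compatible with equivalences. Now 1.2(1) provides $f$.

For the last assertion, use $\Lambda^{gen}$ in place of $\Lambda$. $\square$

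## 4. Positive functions over an archimedean field

In this section $F=\mathbb R$ or $\mathbb C$. We fix an infinitesimal character $\nu$ of $G(F)$.

### 4.1 Stable standard characters

Let $\mathbf H$ be an endoscopic datum and let $\varphi$ be a Langlands parameter for $\mathbf H$. It comes from an essentially discrete parameter of a Levi subgroup $M'$ of $H$. Let $S_\varphi$ be the character induced from the sum of the corresponding packet of $M'_1(F)$. It is the sum of the standard modules attached to $\varphi$. The $S_\varphi$ form a basis of the stable virtual characters of $\mathbf H$ ([She], [IV]).

Let $(\tilde M(\varphi),\mathbf M')$ be the Levi datum defined by $M'$, and let $\lambda(\varphi)\in\mathcal A_{M'}^*$ be the real exponent of $\varphi$. We say that $\varphi$ *lies over* $\nu$ if its infinitesimal character transfers to $\nu$. Up to equivalence there are finitely many such parameters.

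The space of virtual $\omega$-characters of $\tilde G(F)$ is a direct sum of subspaces indexed by the conjugacy classes of pairs $(\tilde M,\lambda)$. The subspace of index $(\tilde M,\lambda)$ is induced from the elliptic tempered characters of $\tilde M(F)$, twisted by the real exponent $\lambda$ ([W] 2.12 and the Langlands classification). Spectral transfer commutes with induction and takes stable elliptic characters to elliptic characters ([IV] 3.2, 3.3). Hence:

(1) the transfer $\Theta_\varphi$ of $S_\varphi$ to $\tilde G(F)$ lies in the summand of index $(\tilde M(\varphi),\lambda(\varphi))$.

### 4.2 A property of the maximally split torus

**Lemma.** *Suppose $F=\mathbb R$. Let $T'$ be the torus of a Borel pair of $H$ defined over $\mathbb R$. If a strongly regular element $\gamma\in K\tilde G(\mathbb R)$ corresponds to an element of $T'(\mathbb R)$, then $\gamma$ lies in the component $\tilde G$.*

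Proof. Let $\tilde G_p$ be the component of $\gamma$, and let $T\subset G_p$ be the torus of the diagram. We first show:

(1) the imaginary roots of $T$ form a system of type $A_1\times\dots\times A_1$.

Identify the dual of $T$ with the torus $\hat T$ normalized by $\tilde s$. Complex conjugation acts on it through an element $h\in\mathcal H$ which preserves a Borel pair of $\hat H$. The automorphisms $ad_h$ and $\tau=ad_{\tilde s}$ of $\hat{\mathfrak g}$ commute. Let $\Phi$ be the system of roots of $\hat G$ negated by $h$. It is stable under $\tau$.

For $\alpha\in\Phi$, let $n$ be the length of its $\tau$-orbit, and let $\epsilon_\alpha$ be the scalar by which $\tau^n$ acts on $\hat{\mathfrak g}_\alpha$. The Killing form gives $\epsilon_\alpha\epsilon_{-\alpha}=1$. Commutation with $ad_h$ gives $\epsilon_\alpha=\epsilon_{-\alpha}$. If $\epsilon_\alpha=1$, the orbit gives a root of $\hat H$ negated by $h$, which is impossible. So $\epsilon_\alpha=-1$ for all $\alpha\in\Phi$.

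Suppose that $\Phi$ has an irreducible component of rank at least two. Replace $\tau$ by its smallest positive power preserving this component; this does not change the $\epsilon_\alpha$. The Dynkin diagram of the component then contains one of the following configurations.

- Two adjacent fixed nodes. Then $\tau X_1=-X_1$ and $\tau X_2=-X_2$, so $\tau$ fixes $[X_1,X_2]$.
- Two adjacent nodes which are exchanged. We can suppose $\tau X_1=X_2$ and $\tau X_2=-X_1$. Again $\tau$ fixes $[X_1,X_2]$.
- A fixed node, with $\tau X_0=-X_0$, adjacent to an orbit of $m$ mutually orthogonal nodes, $m=2$ or $3$. We can suppose that $\tau$ acts by $X_1\mapsto\dots\mapsto X_m\mapsto-X_1$. Then it fixes $ad_{X_1}\cdots ad_{X_m}X_0$.

In each case $\tau$ fixes a root vector, which is a contradiction. This proves (1).

The torus $T$ embeds over $\mathbb R$ in the quasi-split form $G$. So the cocycle defining $G_p$ can be taken with values in $T_{sc}$. Let $L\subset G$ be the centralizer of the split part of $T$; its roots are the imaginary roots. Let $T_L$ be the inverse image of $T$ in $L_{SC}$.

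The torus $T_{sc}/T_L$ is induced, so the cocycle comes from $H^1(\mathbb R,T_L)$. The group $L_{SC}$ is quasi-split. By (1) it is a product of copies of $SL_2$, so $H^1(\mathbb R,L_{SC})$ is trivial. Hence the cocycle is trivial in $G_{SC}$. $\square$

### 4.3 Functions with prescribed transfers

**Proposition.** *Let $w(\tilde M,x)$ be any function of a conjugacy class of Levi spaces and of a real number. There is a $K$-finite function $f\in C_c^\infty(\tilde G(F))$ such that*
$$S_\varphi(f^{\mathbf H})=w(\tilde M(\varphi),|\lambda(\varphi)|)$$
*for every endoscopic datum $\mathbf H$ and every $\varphi$ over $\nu$.*

Proof. We first show:

(1) a relation $\sum a_\varphi\Theta_\varphi=0$ on $\tilde G(F)$ implies $\sum a_\varphi=0$. Here the $\varphi$ may belong to different data.

For each class of Levi data $\mathbf T'$ whose group is a torus, choose a sequence $b_n\in SI(\mathbf T')$ with the following properties:

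- $b_n$ is supported on strongly $\tilde G$-regular elements, and its support in $T'(F)$ shrinks to $1$;
- the $b_n$ are bounded in $L^1$;
- $\chi(b_n)\to1$ for every character $\chi$ of $\mathbf T'$.

By Lemma 1.3(ii), averaging over the automorphisms of $\mathbf T'$ preserves these properties. So we can suppose $b_n$ invariant.

Let $\mathbf M'$ be a Levi datum. Its minimal Levi subgroup $T'$ is a torus. Let $f_{n,\mathbf M'}$ be the element of $SI(\mathbf M')$ which is supported on the regular conjugates of $T'(F)$ and has constant term $b_n$. These elements satisfy the conditions of 1.2(1), so they are the transfers of a function $f_n$ on $K\tilde G(F)$. By 1.2(2) and Lemma 4.2, we can take $f_n$ supported on $\tilde G(F)$.

Let $\varphi$ be a discrete parameter for $\mathbf M'$, and let $W_0$ be the relative Weyl group of $M'$. As $t\to1$ through regular elements of $T'_1(F)$,
$$|W_0|^{-1}D^{M'}(t)^{1/2}S_\varphi(t)\longrightarrow1.$$
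Indeed this limit is the average, over the Whittaker data, of the number of generic members of the packet ([BP] 4.5 and 4.8). That number is $1$, by results of Kostant, Vogan and Shelstad [She].

The Weyl integration formula now gives $S_\varphi(f_{n,\mathbf M'})\to1$. Twisting by a real exponent does not affect the limit, and the family is compatible with constant terms. Hence $\Theta_\varphi(f_n)\to1$ for every $\varphi$. This proves (1).

By 4.1(1), a relation among the $\Theta_\varphi$ splits into relations in each of which $\tilde M(\varphi)$ and $|\lambda(\varphi)|$ are constant. So there is a linear form which takes the value $w(\tilde M(\varphi),|\lambda(\varphi)|)$ on each $\Theta_\varphi$ over $\nu$. These characters span a space of finite dimension, and $K$-finite functions separate virtual characters. The form is therefore given by a $K$-finite function. $\square$

### 4.4 Positivity

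A linear combination of irreducible characters is *effective* if its coefficients are real and nonnegative.

**Corollary.** *Let $f$ be given by Proposition 4.3 with $w(\tilde M,x)=N^x$. If $N$ is large enough, then $D(f^{\mathbf H})>0$ for every datum $\mathbf H$ and every nonzero, effective, stable virtual character $D$ of $\mathbf H$ whose infinitesimal character transfers to $\nu$.*

Proof. An irreducible character equals the character of its standard module plus a combination of standard characters whose exponents have strictly smaller norm ([BW], chapter IV). Write $D=\sum a_\varphi S_\varphi$. It follows that, among the nonzero $a_\varphi$, those for which $|\lambda(\varphi)|$ is maximal are positive. So
$$D(f^{\mathbf H})=\sum a_\varphi N^{|\lambda(\varphi)|}$$
is positive for large $N$.

The effective stable characters in question form a polyhedral cone, and there are finitely many Levi data. It suffices to choose $N$ large enough for the finitely many generators. $\square$

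## 5. Proof of Theorem 2.1

In this section $F$ is a number field. Let $(\nu_\pi,c_\pi)$ be the parameters of $\pi$. Put $U=\{u\}$ in cases (a) and (b), and $U=\{u,u'\}$ in case (c). Fix $V\supset U$ as in 1.4, large enough that $\mathbf H$, its auxiliary data, $H_1^\flat$ and $\pi$ are unramified outside $V$.

### 5.1 Evaluation of effective stable distributions

Let $V'\subset V$, and let $f=\otimes_{v\in V'}f_v$. Here $f_v$ is given by Proposition 3.2 at the finite places and by Corollary 4.4 at the archimedean places.

**Lemma.** *Let $\mathbf H'$ be a global endoscopic datum. Let $D$ be a stable effective sum of irreducible characters of $\mathbf H'_{V'}$, finite at each level, whose infinitesimal character transfers to $\nu$. Then $D(f^{\mathbf H'})\ge0$.*

*The inequality is strict if some $\sigma$ occurring in $D$ satisfies $\mathrm{tr}\,\sigma_v(f_{v,\mathbf H'})>0$ at every finite place $v\in V'$.*

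Proof. Since $D$ is stable, we may use the representatives $f_{v,\mathbf H'}$ at the finite places. Evaluating on them leaves a finite effective combination of characters at the archimedean places. It is stable in each variable, and it is nonzero under the last hypothesis.

Choose an archimedean place $v$. Write this combination as $\sum_\rho D_\rho\otimes\rho$, where $\rho$ runs over the irreducible characters at the other archimedean places. Each $D_\rho$ is effective. It is also stable, by the linear independence of the $\rho$.

By Corollary 4.4, evaluation at $v$ leaves an effective stable combination at the remaining places, which is nonzero if the previous one was. Repeat this for each archimedean place. $\square$

### 5.2 The functions at the distinguished place

Let $\mathbf H'$ be a global datum, let $J$ be an inner form of $H'_1$, and let $KJ$ be its $K$-group. In cases (b) and (c), suppose $J$ quasi-split at the places of $U$. Fix parameters $(\nu',c')$ for $\mathbf H'$.

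For a square-integrable representation $\sigma$ at $u$, let $h_\sigma$ be a pseudo-coefficient. If $u$ is finite, we restrict it to the kernel of the map to $\mathcal A_{H'_u}$. Its trace on a representation is then a positive multiple of a sum of traces of the usual pseudo-coefficient on unramified twists of that representation.

A function $h$ on $KJ(F_U)$ is *special* if it has the following form, according to the case.

(a) $h=h_\varphi$ is the average of the $h_\sigma$ over the packet of a discrete parameter $\varphi$, taken on all the components of $KJ(F_u)$. The infinitesimal character of $\varphi$ is $\nu'_u$, and it takes the value $1$ on no coroot.

(b) $h=\sum m_\sigma h_\sigma$, where $\sum m_\sigma\sigma$ is a stable effective combination of unitary supercuspidal characters.

(c) $h=h_\sigma\otimes h'$, where $\sigma$ is a unitary twist of the Steinberg representation. The function $h'$ at $u'$ has nonnegative traces, which vanish on non-generic representations.

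We denote by $*$ the stable transfer from $KJ$ to $H'_1$.

**Lemma.** *Let $h$ be special. For every function $g$ on $KJ(F_{V-U})$,*
$$S^{\mathbf H'}[\nu',c'](h^*\otimes g^*)=\sum_\rho m_{disc}(\rho)\,\mathrm{tr}\,\rho_U(h)\,\mathrm{tr}\,\rho_{V-U}(g).$$
*The sum is over the discrete automorphic representations of the components of $KJ$ with parameters $(\nu',c')$. For each of them, $\mathrm{tr}\,\rho_U(h)\ge0$.*

Proof. The $u$-component of $h$ is cuspidal. Its elliptic orbital integrals are given by the complex conjugate of a stable character, so they are constant on stable classes. In the real case one uses here that all the components of $KJ$ have the same Kottwitz sign.

The conjugacy classes of $KJ(F_u)$ in a strongly regular elliptic stable class, with centralizer $T$, form a torsor under the image of $H^1(F_u,T_{sc})$ in $H^1(F_u,T)$. The transfer factor of a non-principal datum varies on this torsor by a nontrivial character. So $h$ transfers to zero on every non-principal datum of $J$. By 1.4(4), the left side of the formula is $I^{KJ}[\nu',c'](h\otimes g)$.

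It remains to examine the irreducible unitary representations $\rho_u$ on which the $u$-component of $h$ has nonzero trace.

In case (a) they are discrete series, by 1.5(1). In case (b) they are supercuspidal. In both cases the trace is positive, and the Levi terms of 1.4(3) vanish by 1.5(2).

In case (c) we use Casselman's theorem ([BW], chapter XI; [K2]). On each simple factor of $J_{SC}(F_u)$, the representation $\rho_u$ is a multiple of the Steinberg representation or of the trivial one. Its central exponents along a proper parabolic subgroup are not unitary, so the Levi terms vanish again.

Now let $\rho$ be discrete. Suppose that a simple factor of $J_{SC}(F_u)$ acts trivially on $\rho_u$. This factor is noncompact. By strong approximation, the $F$-simple factor of $J_{SC}$ containing it acts trivially on $\rho$. Then $\rho_{u'}$ is not generic and $\mathrm{tr}\,\rho_U(h)=0$. If no factor acts trivially, $\rho_u$ is square-integrable and $\mathrm{tr}\,\rho_U(h)\ge0$. $\square$

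We draw two consequences. First take $J=H'_1$, with $g$ supported on the quasi-split component at the real places other than $u$. We obtain:

(1) for $h$ special, $S^{\mathbf H'}[\nu',c'](h^*\otimes\,\cdot\,)$ is a stable effective distribution on $\mathbf H'_{V-U}$.

Next take $\mathbf H'=\mathbf H$ and $J=H_1^\flat$. The hypothesis of the theorem provides a special function $h^\flat$ with $\mathrm{tr}\,\pi_U(h^\flat)>0$. In case (b) we keep only the constituents which have the central character of $\pi_u$. In case (c) we take $h'=f_{u',\mathbf H}$, where $f_{u'}$ is given by the generic version of Proposition 3.2 for $\pi_{u'}$.

By the linear independence of characters, the right side of the lemma is not identically zero in $g$. Let $h_\pi$ be the corresponding special function on $KH_1$. In cases (b) and (c) it is $h^\flat$ itself. In case (a) it is attached to the parameter of $\pi_u$, and $h_\pi^*$ agrees with $h^{\flat*}$ up to sign on the stable characters with infinitesimal character $\nu_{\pi,u}$ [She]. Thus:

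(2) the distribution $D_\pi=S^{\mathbf H}[\nu_\pi,c_\pi](h_\pi^*\otimes\,\cdot\,)$ is nonzero.

### 5.3 End of the proof

We choose a function $f_U$ on $\tilde G(F_U)$ with the following property.

(1) For every term $(\mathbf H',\nu',c')$ of 1.4(1), the distribution $S^{\mathbf H'}[\nu',c'](f_U^{\mathbf H'}\otimes\,\cdot\,)$ is a finite sum of distributions of the form 5.2(1). For $(\mathbf H,\nu_\pi,c_\pi)$, one of the summands is $D_\pi$.

In case (a), apply Proposition 4.3 with $w(\tilde G,x)=1$ and $w(\tilde M,x)=0$ for $\tilde M\ne\tilde G$. Consider the stable characters of $\mathbf H'_u$ with infinitesimal character $\nu'_u$. If $\mathbf H'_u$ is not elliptic, they vanish on $f_u^{\mathbf H'}$. If it is elliptic, they take the same values on $f_u^{\mathbf H'}$ as on $\sum_\varphi h_\varphi^*$, where $\varphi$ runs over the discrete parameters with that infinitesimal character.

The eigenvalues of $ad\,\nu'_u$ on the Lie algebra of $\hat H'$ are among those of $ad\,\nu_u$ on $\hat{\mathfrak g}$. None of them is $1$, so the $h_\varphi$ are special. This gives (1) in case (a).

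In cases (b) and (c), form the sum of the translates of the $u$-component of $h_\pi$ under the finite group through which $\mathrm{Aut}(\mathbf H_u)$ acts. This sum is cuspidal and invariant. By 1.2(1), it is the transfer to $\mathbf H_u$ of a function $f_u$ whose transfers to all inequivalent Levi data vanish. By Lemma 1.3(ii), each translate is again of the same type. In case (c), $f_{u'}$ is the function already chosen. This gives (1) in the remaining cases.

Choose a representation $\sigma$ occurring in $D_\pi$. At each finite place $v\in V-U$, take $f_v$ from Proposition 3.2 for $(\mathbf H_v,\sigma_v)$. At each archimedean place $v\in V-U$, take $f_v$ from Corollary 4.4. Let $f$ be the product of all these functions.

By Lemma 1.3(iii), the global transfers of $f$ are the products of the local ones. By (1) and Lemma 5.1, every term on the right of 1.4(1) is nonnegative, and the term $(\mathbf H,\nu_\pi,c_\pi)$ is positive. Hence
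$$I^{\tilde G}[\nu,c](f)>0.$$
The function $f$ is supported on the component $\tilde G$. So 1.4(2) provides the representation $\Pi$ of $G(\mathbb A)$. $\square$

## 6. Proof of Theorem 2.3

### 6.1 The endoscopic data

Let $G=PGSO(8)$ be split, let $\theta$ be a pinned automorphism of order three, and take $\omega=1$. Then $\hat G=Spin_8(\mathbb C)$. Centralizers of semisimple elements of $\hat G\hat\theta$ are connected, and the Galois action is trivial. So every endoscopic datum, local or global, has $\mathcal H=\hat H\times W_F$.

The elliptic data correspond to the three nodes of the twisted affine diagram (cf. [G]):

- $\tilde s=\hat\theta$, with $H=G_2$;
- $\tilde s=s\hat\theta$, where $s$ is an involution of $G_2(\mathbb C)$, with $\hat H=SO_4(\mathbb C)\subset G_2(\mathbb C)$ and $H=SO(4)$;
- a datum with $\hat H=PGL_3(\mathbb C)$ and $H=SL(3)$.

Let $r$ be one of the three eight-dimensional representations of $\hat G$. It restricts to $r_7\oplus1$ on $G_2(\mathbb C)$ and to $Ad$ on $PGL_3(\mathbb C)$.

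The map $1-\hat\theta$ is bijective on $Z(\hat G)$, which has order $4$. Hence $\mathrm{Aut}(\mathbf H)=Z(\hat G)\times\hat H$, and this group acts trivially on $SI(\mathbf H)$. The Tamagawa number of $G$ is $4$. So the formula of [VI] 5.1 shows that $i(\tilde G,\mathbf H)$ is the inverse of the Tamagawa number of $H$.

The same value holds for the ordinary elliptic data of $G_2$, whose groups are $G_2$, $SO(4)$ and $PGL(3)$. Omitting functions and parameters, the two instances of 1.4(1) read
$$(1)\qquad I^{\tilde G}=S^{G_2}+\tfrac12S^{SO(4)}+S^{SL(3)},\qquad I^{G_2}=S^{G_2}+\tfrac12S^{SO(4)}+\tfrac13S^{PGL(3)}.$$
The $K$-group $KG_2$ consists of all the forms of $G_2$.

The dual of a proper Levi subgroup $L$ of $SO(4)$ is also a Levi subgroup of $G_2(\mathbb C)$. It is a torus or a group $GL_2$, and its connected centre contains $s$. Thus $L$ defines the same Levi datum whether it is viewed in $SO(4)$ or in $G_2$. This is true both for $\tilde G$ and for the untwisted group $G_2$. By Lemma 1.3(i), for local functions $\phi$ on $K\tilde G$ and $f$ on $KG_2$,
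$$(2)\qquad(\phi^{SO(4)})_L=(\phi^{G_2})_L,\qquad(f^{SO(4)})_L=(f^{G_2})_L.$$

### 6.2 Matching functions

Fix an infinitesimal character $\nu$ of $G(F_\infty)$. At an archimedean place, the assertions of the next lemma concern only characters whose infinitesimal character transfers to $\nu_v$.

**Lemma.** *Let $v$ be a place, and let $\sigma$ be an irreducible representation of $SL_3(F_v)$ or of a component of $KG_2(F_v)$. There are functions $\phi$ on $K\tilde G(F_v)$ and $f$ on $KG_2(F_v)$ such that:*

*(i) $\phi^{G_2}=f^{G_2}$ and $\phi^{SO(4)}=f^{SO(4)}$;*

*(ii) $f$ has nonnegative trace on all irreducible representations, and positive trace on $\sigma$ if $\sigma$ is a representation of $KG_2(F_v)$;*

*(iii) $\phi^{SL(3)}$ has the positivity property of Proposition 3.2 or of Corollary 4.4. If $v$ is finite and $\sigma$ is a representation of $SL_3(F_v)$, the trace on $\sigma$ is positive.*

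Proof. Suppose $v$ finite. Let $\phi_0$ be given by Proposition 3.2 for $\sigma$, and let $f$ be the representative of $\phi_0^{G_2}$ constructed there. By 6.1(2), the difference $f^{SO(4)}-\phi_0^{SO(4)}$ is cuspidal. By 1.2(1), it is the transfer of a function $\phi_1$ whose transfers to $G_2$ and $SL(3)$ vanish. Take $\phi=\phi_0+\phi_1$.

Suppose $v$ archimedean. The proper Levi subgroups of $G_2$ have trivial $R$-groups. By [A2], the virtual characters of $KG_2(F_v)$ therefore have a basis made of two kinds of elements:

- the characters induced from essentially square-integrable representations of Levi subgroups, $G_2$ included;
- elliptic tempered characters attached to nontrivial elements of $R$-groups.

Choose $f$ with trace $N^{|\lambda|}$ on an element of the first kind with real exponent $\lambda$, and with trace $0$ on the elements of the second kind.

An irreducible tempered character is a positive multiple of an element of the first kind, plus elements of the second kind. So its value on $f$ is positive. A nontempered standard module is an element of the first kind. As in 4.4, its Langlands quotient has positive trace when $N$ is large. This gives (ii).

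For a non-discrete parameter $\varphi$ of $H=G_2$ or $H=SO(4)$, we have $S_\varphi(f^H)=N^{|\lambda(\varphi)|}$, by 6.1(2). The function $\phi_0$ of Corollary 4.4 gives the same values.

By 1.2(1), applied to cuspidal functions, the transfers to $K\tilde G(F_v)$ of the $S_\varphi$ with $\varphi$ discrete for $G_2$ or $SO(4)$ are linearly independent modulo properly induced characters. So we can change $\phi_0$ into a $K$-finite function $\phi$ with $S_\varphi(\phi^H)=S_\varphi(f^H)$ for these $\varphi$, without changing its values on properly induced characters. This gives (i). The group $SL_3(F_v)$ has no discrete parameter, so (iii) is preserved. $\square$

### 6.3 End of the proof

Call a family $c=(c_v)$ of semisimple classes of $\hat G$ *liftable* if, for almost all $v$, $r(c_v)$ is the Satake parameter of a fixed isobaric automorphic representation of $GL_8(\mathbb A)$.

(1) The family $c$ is liftable if it comes from an automorphic representation of one of the following groups: a proper Levi subgroup of $G_2$ or of $SL(3)$; the endoscopic group $PGL(3)$ of $G_2$; an elliptic endoscopic torus of $SL(3)$.

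For a split torus this is clear. For a representation $\sigma$ of a Levi subgroup $GL(2)$, with central character $\eta$, the lifting is
$$\sigma\boxplus\sigma^\vee\boxplus Ad\,\sigma\boxplus1\quad\text{or}\quad\sigma\boxplus\sigma^\vee\boxplus\eta\boxplus\eta^{-1}\boxplus1\boxplus1.$$
It is automorphic by [GJ]. For a representation $\sigma$ of $PGL(3)$, the lifting is $\sigma\boxplus\sigma^\vee\boxplus1\boxplus1$.

An elliptic endoscopic torus of $SL(3)$ is attached to a cyclic cubic field $E$. In that case $r(c)$ is the sum of the two nontrivial characters of $\mathrm{Gal}(E/F)$ and of two representations induced from Hecke characters of $E$. It is automorphic by [AC].

(2) The family $c$ is liftable if it comes from an automorphic representation of the group of a component of $K\tilde G$.

Such a group is $PGSO(q)$, for a quadratic form $q$ of dimension $8$ and trivial discriminant. The map $SO(q)\to PGSO(q)$ is dual to $r$. We use the theorem of Labesse and Schwermer [LS]: the pullback of a cuspidal representation, along a morphism which is a central isogeny on derived groups, contains a cuspidal representation. Applied to the cuspidal support, it gives an automorphic representation of $SO(q)$ with parameters $r(c)$. This transfers weakly to $GL(8)$ by [Shi], whose only hypothesis is supplied by [H].

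We can now prove the theorem. In case (i), twist $\tau$ to make it unitary, and let $\pi$ be a cuspidal representation of $SL_3(\mathbb A)$ contained in its restriction [LS]. In case (ii), assertion (1) allows us to suppose $\pi$ cuspidal. Let $(\nu,c)$ be the transfer to $G$ of the parameters of $\pi$, with $V$ large. We must show that $c$ is liftable.

Suppose that it is not. By (2), $I^{\tilde G}[\nu,c]=0$. Consider the parameters $(\nu',c')$ which map to $(\nu,c)$. By (1), for all of them:

- the terms of $PGL(3)$ vanish;
- the Levi terms of $I^{G_2}$ and of $I^{SL(3)}$ vanish;
- the proper endoscopic terms of $I^{SL(3)}$ vanish.

So $I^{G_2}[\nu',c']$ and $S^{SL(3)}[\nu',c']$ are the traces on the corresponding parts of the discrete spectra. In particular they are effective.

For $v\in V$, take $\phi_v$ and $f_v$ from Lemma 6.2 with $\sigma=\pi_v$. Subtract the two identities 6.1(1), the second being summed over the parameters of $G_2$ above $(\nu,c)$. The stable terms of $G_2$ and $SO(4)$ cancel, by Lemma 6.2(i). We obtain
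$$0=I^{\tilde G}[\nu,c](\phi)=\sum_{(\nu',c')}I^{G_2}[\nu',c'](f)+\sum_{(\nu',c')}S^{SL(3)}[\nu',c'](\phi^{SL(3)}).$$
The terms of the first sum are nonnegative by Lemma 6.2(ii). Those of the second are nonnegative by Lemma 6.2(iii) and Lemma 5.1. The term which contains $\pi$ is positive. This contradiction proves the theorem. $\square$

**Bibliography**

[A1] J. Arthur: *A stable trace formula I, II, III*, J. Inst. Math. Jussieu 1 (2002); Invent. Math. 143 (2001); Ann. of Math. 158 (2003)

[A2] J. Arthur: *On elliptic tempered characters*, Acta Math. 171 (1993)

[A3] J. Arthur: *On local character relations*, Selecta Math. 2 (1996)

[A4] J. Arthur: *The endoscopic classification of representations*, AMS Colloquium Publ. 61 (2013)

[AC] J. Arthur, L. Clozel: *Simple algebras, base change, and the advanced theory of the trace formula*, Ann. of Math. Studies 120 (1989)

[BB] V. Blomer, F. Brumley: *On the Ramanujan conjecture over number fields*, Ann. of Math. 174 (2011)

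[BDK] J. Bernstein, P. Deligne, D. Kazhdan: *Trace Paley–Wiener theorem for reductive p-adic groups*, J. Analyse Math. 47 (1986)

[BP] R. Beuzart-Plessis: *A local trace formula for the Gan–Gross–Prasad conjecture for unitary groups: the archimedean case*, Astérisque 418 (2020)

[BW] A. Borel, N. Wallach: *Continuous cohomology, discrete subgroups, and representations of reductive groups*, 2nd ed., AMS (2000)

[BZ] J. Bernstein, A. Zelevinsky: *Induced representations of reductive p-adic groups I*, Ann. Sci. ENS 10 (1977)

[CG] G. Chenevier, W. T. Gan: *Triality and functoriality*, preprint

[FKS] J. Fintzen, T. Kaletha, L. Spice: *A twisted Yu construction, Harish-Chandra characters, and endoscopy*, Duke Math. J. 172 (2023)

[G] W. T. Gan: *Triality and adjoint lifting for GL(3)*, preprint (2025)

[GJ] S. Gelbart, H. Jacquet: *A relation between automorphic representations of GL(2) and GL(3)*, Ann. Sci. ENS 11 (1978)

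[GRS] D. Ginzburg, S. Rallis, D. Soudry: *A tower of theta correspondences for* $G_2$, Duke Math. J. 88 (1997)

[H] C. Halleck-Dubé: *The weighted fundamental lemma for non-split groups*, arXiv:2611.26750

[K1] R. Kottwitz: *Rational conjugacy classes in reductive groups*, Duke Math. J. 49 (1982)

[K2] R. Kottwitz: *Tamagawa numbers*, Ann. of Math. 127 (1988)

[Ka] D. Kazhdan: *Cuspidal geometry of p-adic groups*, J. Analyse Math. 47 (1986)

[KrS] A. Kret, S. W. Shin: *Galois representations for general symplectic groups*, J. Eur. Math. Soc. 25 (2023)

[KS] R. Kottwitz, D. Shelstad: *Foundations of twisted endoscopy*, Astérisque 255 (1999)

[Lab] J.-P. Labesse: *Cohomologie, stabilisation et changement de base*, Astérisque 257 (1999)

[LRS] W. Luo, Z. Rudnick, P. Sarnak: *On the generalized Ramanujan conjecture for GL(n)*, Proc. Sympos. Pure Math. 66, part 2 (1999)

[LS] J.-P. Labesse, J. Schwermer: *Central morphisms and cuspidal automorphic representations*, J. Number Theory 205 (2019)

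[Mok] C. P. Mok: *Endoscopic classification of representations of quasi-split unitary groups*, Mem. AMS 235 (2015)

[Sha] F. Shahidi: *A proof of Langlands' conjecture on Plancherel measures; complementary series for p-adic groups*, Ann. of Math. 132 (1990)

[She] D. Shelstad: *Characters and inner forms of a quasi-split group over* $\mathbb R$, Compositio Math. 39 (1979); *Tempered endoscopy for real groups III*, Represent. Theory 12 (2008)

[Shi] S. W. Shin: *Weak transfer from classical groups to general linear groups*, Essential Number Theory 3 (2024)

[SR] S. Salamanca-Riba: *On the unitary dual of real reductive Lie groups and the* $A_{\mathfrak q}(\lambda)$ *modules: the strongly regular case*, Duke Math. J. 96 (1999)

[W] J.-L. Waldspurger: *La formule des traces locale tordue*, in C. Moeglin, J.-L. Waldspurger, Mem. AMS 251 (2018)

[Wa] N. Wallach: *On the constant term of a square integrable automorphic form*, in Operator algebras and group representations II, Pitman (1984)

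The following are chapters of C. Moeglin, J.-L. Waldspurger: *Stabilisation de la formule des traces tordue*, Progress in Math. 316 and 317 (2016).

[I] *Endoscopie tordue sur un corps local*

[IV] *Transfert spectral archimédien*

[VI] *La partie géométrique de cette formule*, arXiv:1406.2257

[X] *Stabilisation spectrale*, arXiv:1412.2981
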